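\documentclass[11pt]{article}
\usepackage[width=15cm,top=3.5cm,bottom=3.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\CC}{\mathbb C}
\newcommand{\uu}{\mathbf u}
\newcommand{\IP}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Generalized K\"ahler metrics from large Hamiltonian deformations of Fano manifolds}
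\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every holomorphic Poisson structure on a Fano manifold, however large, is the Poisson structure of a generalized K\"ahler metric of symplectic type in the anticanonical class. This removes the smallness hypothesis from the construction of Hitchin and Gualtieri. It also determines the generalized K\"ahler cone of every Poisson structure on a Fano manifold of Picard number one, for instance on projective space. The proof uses a fully nonlinear version of the generalized K\"ahler--Ricci flow which diffuses rapidly along the symplectic leaves.
\end{abstract}
\tableofcontents

\section{Introduction}

A generalized K\"ahler manifold \cite{GHR} carries two complex structures $I,J$ compatible with one metric, and Hitchin \cite{H1} showed that their commutator defines the imaginary part $Q$ of a holomorphic Poisson tensor $\sigma$. For structures of symplectic type, the whole geometry is encoded in a symplectic form $F$ which tames $I$ and solves
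\begin{equation}\label{gk}
FI+I^*F=FQF.
\end{equation}
When $Q=0$ this says that $F$ is K\"ahler. In general, the holomorphic Poisson manifold and the class $[F]$ take over the roles of the complex manifold and the K\"ahler class \cite{BGZ,ASU2}. The basic existence question is therefore: given $\sigma$, which classes contain a taming solution of \eqref{gk}?

The general constructions in the literature are perturbative. Hitchin \cite{H2}, on del Pezzo surfaces, and Gualtieri \cite{G1}, on Fano manifolds of any dimension, obtain solutions by flowing a K\"ahler form along a Poisson vector field. Goto's stability theorem \cite{Go1,Go2} and Gualtieri's Hamiltonian deformations \cite{G2} apply to all compact K\"ahler manifolds. In each case positivity is obtained by continuity from the K\"ahler metric, so that the result concerns $t\sigma$ for small $t$, or equivalently small multiples of a K\"ahler class. The recent work of Apostolov, Pym and Streets \cite{APS} on constant scalar curvature is set in the same semiclassical regime. In the presence of torus symmetry there are explicit descriptions which go further \cite{BQT,ASU1}. The generalized K\"ahler--Ricci flow, whose existence time on K\"ahler manifolds was determined by Streets \cite{S2}, goes the wrong way for this problem: on a Fano manifold it fixes $\sigma$ and shrinks the class.

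In this paper we solve the problem without any smallness or symmetry assumption for the anticanonical ray of a Fano manifold. Our main result, Theorem~\ref{main}, states that \emph{for every holomorphic Poisson structure on a Fano manifold $M$, every positive multiple of $c_1(M)$ contains a taming solution of \eqref{gk}}. The solution is produced by the flow construction of \cite{G1,G2}, applied to a suitable time-dependent Hamiltonian. When $b_2(M)=1$ this answers the existence question completely (Corollary~\ref{cone}). We do not treat classes off the anticanonical ray.

The proof rests on the fact that a large Poisson tensor is small in the right metric. After fixing notation in Section~\ref{notation}, we introduce in Section~\ref{operator} a modification of the Monge--Amp\`ere operator whose linearization is very large along the symplectic leaves. Thanks to the Jacobi identity, it satisfies Bochner formulas in which no curvature appears. In Section~\ref{flows} we use it to define two flows and prove a continuation criterion for both. The first flow produces, in Section~\ref{small}, K\"ahler metrics in a fixed class for which $\sigma$ is uniformly as small as we please. These metrics degenerate, so the perturbative theorems give no uniform information about them. Instead, in Section~\ref{large} we switch on $\sigma$ with the second flow, using estimates which involve no background geometry.

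We borrow several tools from the theory of pluriclosed flow. The use of a $1$-form and a function, each solving a heat equation, comes from \cite{S1} (see also \cite{AFSU}), and Lemma~\ref{area} is a variant of the Gaussian estimate in \cite[\S2.3]{S2}.

\section{Notation and basic operations on taming forms}\label{notation}

Let $(M,I)$ be a compact complex manifold of dimension $n$, with holomorphic coordinates $x^i$ and a holomorphic Poisson tensor $\sigma^{ij}=\sigma(dx^i,dx^j)$. Bivectors and $2$-forms are viewed as bundle maps by contraction in the first slot, and $dd^c=i\del\delbar$ with $d^c=\frac i2(\delbar-\del)$. We put
\[
Q=-2(\sigma+\ol\sigma),
\]
so that the tensor called $\sigma$ in \cite{G2} is our $-i\sigma$. Since our results hold for all $\sigma$, such constants play no role.

By \cite[Theorem 6.2]{G1} (see also \cite[\S1]{BGZ}), a real closed $2$-form $F$ which tames $I$ and solves \eqref{gk} is the same as a generalized K\"ahler structure of symplectic type with Poisson tensor $Q$. Its second complex structure is $J=I-QF$, and its metric is $g(\xi,\xi)=F(\xi,I\xi)$.

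\subsection{Brackets}
Given a symplectic form $F$, define $X_a$ by $i_{X_a}F=-i\,da$ and put $[a,b]=X_ab$, a constant multiple of the Poisson bracket of $F$. Write
\[
H^{i\bar j}=[x^i,\bar x^j],\qquad \tau^{ij}=[x^i,x^j],\qquad
X^i=[x^i,\cdot\,]=H^{i\bar j}\del_{\bar j}+\tau^{ij}\del_j,\qquad \ol X{}^j=[\,\cdot\,,\bar x^j].
\]
Then $F$ tames $I$ if and only if $H>0$. Multiplying \eqref{gk} on both sides by $F^{-1}$ shows that it is equivalent to $\tau=\sigma$. We shall consider taming forms with $\tau=\kappa\sigma$ for a constant $\kappa\in[0,1]$. For these, the Jacobi identity gives
\begin{equation}\label{jacobi}
X^kH^{i\bar l}-X^iH^{k\bar l}=\ol X{}^l\tau^{ki}=H^{m\bar l}\del_m\tau^{ki}.
\end{equation}

All norms refer to the Hermitian metric $h=H^{-1}$, which is comparable to $g$ when $|\tau|$ is small. Holomorphic coordinates are \emph{normal} at a point if $h_{i\bar j}=\delta_{ij}$ and $\del_kh_{i\bar j}+\del_ih_{k\bar j}=0$ there. They always exist, and are unique up to a unitary transformation and terms of third order. Hence first derivatives of tensors, computed in normal coordinates, have well-defined norms. In such coordinates $\del_{\bar k}H^{i\bar l}$ is skew in $k,i$, so that for small $|\tau|$ equation \eqref{jacobi} gives
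\begin{equation}\label{dH}
|dH|\le C\kappa|\del\sigma|.
\end{equation}

We identify a real vector field $Y$ with its components $Y^i$. We write $\del_Y=Y^k\del_k$, and $\del Y$ for the matrix $(\del_kY^i)$. A matrix $B$ acts on bivectors by $B\cdot\sigma=B\sigma+\sigma B^T$. Note that
\begin{equation}\label{sharp}
Y^i=-i\,(i_YF)(X^i).
\end{equation}

\subsection{Weights and the flow construction}
A \emph{weight of degree} $a\in\mathbb R$ is a collection of real functions $\varphi$ on the charts such that $e^{-\varphi}|dx^1\cdots dx^n|^{2a}$ is globally defined. Weights of degree $0$ are functions, and $\log\det h$ has degree $-1$. The form $\theta_\varphi=dd^c\varphi$ represents $2\pi a\,c_1(M)$. The \emph{modular vector field}
\[
W_\varphi^i=\sigma^{ji}\del_j\varphi-a\,\del_j\sigma^{ji}
\]
is global and depends linearly on $\varphi$. Locally it is the sum of a Hamiltonian vector field and a holomorphic Poisson vector field. Thus $W=W_\varphi$ satisfies
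\begin{equation}\label{modular}
\del_{\bar k}W^i=\sigma^{ji}\varphi_{j\bar k},\qquad
\del_W\sigma=\del W\cdot\sigma,\qquad
\Lie_WQ=0,\qquad \Lie_WI=Q\theta_\varphi .
\end{equation}

The flow construction \cite{H2,G1,G2}, with a time-dependent Hamiltonian as in \cite[\S7]{BGZ}, takes the following form.

\begin{lemma}\label{flowcon}
Let $\chi_t$ be a family of weights and let the closed forms $\FF_t$ solve
\begin{equation}\label{transport}
(\del_t+\Lie_{W_\chi})\FF=\theta_\chi .
\end{equation}
If $\FF$ solves \eqref{gk} initially then it does so at all times, and $J=I-Q\FF$ is carried along by the flow of $W_\chi$. Under a variation of $\chi$ by a function $\chi'$, with fixed initial form, the variation of $\FF$ is
\[
\FF'=dd^ck-\Lie_{W_k}\FF,
\]
where $(\del_t+W_\chi)k=\chi'$ and $k$ vanishes initially.
\end{lemma}
\begin{proof}
Let $D=\del_t+\Lie_{W_\chi}$. By \eqref{modular}, $D$ annihilates both $\FF I+I^*\FF-\FF Q\FF$ and $I-Q\FF$. It also follows from \eqref{modular} that $DW_k=W_{\chi'}$ and $D\,d^ck=d^c\chi'+i_{W_k}\theta_\chi$. Hence the stated expression satisfies $D\FF'=dd^c\chi'-\Lie_{W_{\chi'}}\FF$, which is the variation of \eqref{transport}.
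\end{proof}

Finally, for $\tau=\kappa\sigma$ and a weight $u$ of degree $a$, formula \eqref{sharp} gives in each chart
\begin{equation}\label{moser}
\theta_u-\kappa\Lie_{W_u}F=-\Lie_YF,\qquad Y^i=-\tfrac12X^iu-a\,\del_j\tau^{ji}.
\end{equation}

\section{A leafwise modification of the Monge--Amp\`ere operator}\label{operator}

Fix $0<p\le\frac14$ and $\eps>0$. With $\sigma$ written as a skew matrix in a unitary frame, define
\[
\Psi=\tr\,(1+\eps^{-2}\sigma\sigma^*)^p,\qquad G=\Psi+\log\det h,\qquad Z=W_G .
\]
Thus $\Psi$ is a smooth function of $(\sigma,H)$, and $G$ is a weight of degree $-1$.

\subsection{Linear algebra}
Let $P$ be the $(1,0)$-differential of $\Psi$ in the variable $\sigma$, and let $\Psi''(\zeta,\zeta')$ be its Levi form, antilinear in $\zeta'$. Put
\[
q(x)=px(1+x)^{p-1},\qquad \Lambda=2q(\eps^{-2}\sigma\sigma^*),\qquad L=1+\Lambda .
\]

\begin{lemma}\label{algebra}
In a unitary frame we have $0\le\Lambda\le2p\Psi$, and:
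\begin{itemize}
\item[i)] $P(B\cdot\sigma)=\tr(B\Lambda)$;
\item[ii)] $\Psi''(\zeta,\zeta)\ge p^2|\zeta|^2/(\eps^2+|\sigma|^2)$;
\item[iii)] $|P(\zeta)|^2+|d\Lambda(\zeta)|^2\le C\,\Psi\,\Psi''(\zeta,\zeta)$;
\item[iv)] $\Psi''(B\cdot\sigma,B\cdot\sigma)\le\tr(B\Lambda B^*)+\frac12|B|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
By scaling take $\eps=1$. We have $P(\zeta)=p\tr((1+\sigma\sigma^*)^{p-1}\zeta\sigma^*)$. This gives \emph{i)}, since $(\sigma^*\sigma)^T=\sigma\sigma^*$.

Take a singular value decomposition $\sigma=u_1\,\mathrm{diag}(s_i)\,u_2^*$. Put $x_i=s_i^2$ and let $\zeta_{ij}$ be the entries of $u_1^*\zeta u_2$. Writing $q[x,y]$ for the divided difference, the formula for the derivative of a matrix function gives
\[
\Psi''(\zeta,\zeta)=\sum q[x_i,x_j]\,|\zeta_{ij}|^2,\qquad
d\Lambda(\zeta)_{ij}=2q[x_i,x_j]\,(\zeta_{ij}s_j+s_i\ol{\zeta_{ji}}).
\]
The function $q$ is concave, and $q'=p(1+x)^{p-2}(1+px)\ge p^2(1+x)^{p-1}$. This gives \emph{ii)} and, by Cauchy--Schwarz, the bound on $P$. Concavity gives $x_jq[x_i,x_j]\le q(x_j)$, and hence the bound on $d\Lambda$.

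For \emph{iv)} put $m=q+\frac14$. Since $2xq'-q\le q/(1+x)\le\frac14$, the function $m^2/x$ is nonincreasing. This is equivalent to
\[
q[x,y]\Big(\frac{x}{m(x)}+\frac{y}{m(y)}\Big)\le1 .
\]
For $\zeta=B\cdot\sigma$ we have $\zeta_{ij}=b_{ij}s_j+s_ib'_{ij}$, where $b=u_1^*Bu_1$ and $b'=u_2^*B^Tu_2$. Cauchy--Schwarz now yields
\[
\Psi''(\zeta,\zeta)\le\sum\big(m(x_j)|b_{ij}|^2+m(x_i)|b'_{ij}|^2\big)=2\tr(B\,m(\sigma\sigma^*)B^*).\qedhere
\]
\end{proof}

We raise and lower indices with $h$. By \emph{i)} and the invariance of $\Psi$ under changes of frame, $\del\Psi/\del H^{k\bar l}=-\Lambda_{k\bar l}$. So in any chart
\begin{equation}\label{dG}
dG=\vartheta+\ol\vartheta-L_{k\bar l}\,dH^{k\bar l},\qquad \vartheta=P(d\sigma).
\end{equation}
The Jacobi identity for $\sigma$ says that $Y=\sigma^{ki}\del_k$ satisfies $\del_Y\sigma=\del Y\cdot\sigma$. Applying $P$, we obtain
\begin{equation}\label{key}
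\sigma^{ji}P(\del_j\sigma)=\Lambda^m_k\del_m\sigma^{ki},\qquad\text{and so}\qquad
Z^i=L^m_k\del_m\sigma^{ki}-\sigma^{ji}L_{k\bar l}\del_jH^{k\bar l}.
\end{equation}

\subsection{Bochner formulas}
Consider a family of taming forms with $\tau=\kappa(t)\sigma$ which satisfies
\begin{equation}\label{general}
\dot F=\theta_G-\kappa\Lie_ZF-\Lie_UF
\end{equation}
for some family of vector fields $U$. Define
\[
A^{i\bar j}=L_{k\bar l}\big(H^{i\bar l}H^{k\bar j}+\tau^{ki}\ol{\tau^{lj}}\big)\ \ge L^{i\bar j},\qquad
\Delta=A^{i\bar j}\del_i\del_{\bar j},\qquad \Box=\del_t-\Delta .
\]
The operator $\Box$ acts on tensors componentwise, in a time-independent chart. For a $2$-form $\beta$ with $\beta^{1,1}=i\beta_{i\bar j}dx^i\wedge d\bar x^j$ we write $A\cdot\beta=A^{i\bar j}\beta_{i\bar j}$. In normal coordinates, put
\[
\rho^2=\sum_k\Psi''(\del_k\sigma,\del_k\sigma).
\]

Whenever $\kappa\neq0$ we assume that
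\begin{equation}\label{standing}
\eps\le\delta,\qquad|\sigma|\le\delta,\qquad\Psi\le E,\qquad \nu:=\delta E^2\ \text{is small}.
\end{equation}
The constants in $O(\cdot)$ depend only on $n$, $p$ and a bound for the lengths of the vector fields named $U,V,W,Y$. Lemma~\ref{algebra}, together with \eqref{dH} and \eqref{key}, gives in normal coordinates
\begin{equation}\label{sizes}
\del\sigma,\ dH=O(\delta\rho),\qquad dL,\ dA=O(E\rho),\qquad d\Psi=O(E^{1/2}\rho),\qquad Z=O(\delta E\rho).
\end{equation}
In the \emph{K\"ahler case}, by which we mean $\kappa=0$ and $U=0$, we have $dH=0$ in normal coordinates. The error terms in the next two statements are then absent, and \eqref{standing} is not needed.

\begin{proposition}\label{metric}
In any chart, $\Box H$ is the sum of a polynomial of degree at most two in $dH$ and a term linear in $dU$, with coefficients smooth in $(x,t,H,U)$. In normal coordinates, up to errors $O(\nu(\rho^2+\rho+|dU|))$,
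\begin{align}
\Box H^{i\bar j}&=-\Psi''(\del_j\sigma,\del_i\sigma)+\del_jU^i+\ol{\del_iU^j},\label{boxH}\\
\Box\Psi&=-\rho^2-2\Re\tr(\Lambda\,\del U),\label{boxPsi}\\
\Box G&=-2\Re\tr(L\,\del U).\label{boxG}
\end{align}
\end{proposition}
\begin{proof}
Put $S^{k\bar l}=\frac12(X^k\ol X{}^l+\ol X{}^lX^k)$ and $\beta=\frac12(\vartheta-\ol\vartheta)$, and consider the real operator
\[
\mathcal Sa=L_{k\bar l}S^{k\bar l}a+\beta(X_a).
\]
The $(2,0)$ part of its symbol vanishes because $L\sigma$ is skew, so its principal part is $\Delta$. By \eqref{key}, $\vartheta(X^i)=-\Lambda^m_k\del_m\tau^{ki}$. Using \eqref{jacobi} and then \eqref{dG}, we find
\[
\mathcal Sx^i=\tfrac12L_{k\bar l}X^iH^{k\bar l}+L^m_k\del_m\tau^{ki}+\beta(X^i)
=-\tfrac12X^iG+\del_k\tau^{ki}=:Y_0^i .
\]
Therefore $\mathcal S=\Delta+Y_0$. By \eqref{moser}, equation \eqref{general} says that $\del_t+Y_0+U$ preserves $F$, and so is a derivation of the bracket. The fields $X^k,\ol X{}^l$ are derivations as well. Consequently the operator $\mathcal D=\Box+U=(\del_t+Y_0+U)-\mathcal S$ satisfies
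\begin{align*}
\mathcal D[a,b]={}&[\mathcal Da,b]+[a,\mathcal Db]+d\beta(X_a,X_b)
+[L_{k\bar l},b]\,S^{k\bar l}a+[a,L_{k\bar l}]\,S^{k\bar l}b\\
&-L_{k\bar l}\big([X^ka,\ol X{}^lb]+[\ol X{}^la,X^kb]\big).
\end{align*}
Take $a=x^i$ and $b=\bar x^j$, so that $\mathcal Da=U^i$ and $\mathcal Db=\ol{U^j}$. Only first derivatives of $H,\sigma,U$ occur on the right, and the first assertion follows.

In normal coordinates, all the terms containing $L$ are $O(\delta E\rho^2)$ by \eqref{sizes}. In $d\vartheta=dP\wedge d\sigma$ the holomorphic Hessian of $\Psi$ drops out by symmetry, and $\del P/\del H=-\del\Lambda/\del\sigma$. Hence
\[
d\beta=-\Psi''(\del_k\sigma,\del_l\sigma)\,dx^k\wedge d\bar x^l+O(\delta E\rho^2).
\]
Since $X_a=\del_{\bar i}+O(\delta)$ and $X_b=-\del_j+O(\delta)$, we obtain \eqref{boxH}, with $\delta E$ in place of $\nu$ in the error. As $\sigma$ is holomorphic, the chain rule gives
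\[
\Box\Psi=-\Lambda_{k\bar l}\Box H^{k\bar l}-A^{i\bar j}\Psi''(\del_i\sigma,\del_j\sigma)+O(\nu\rho^2),\qquad
\Box\log\det h=-\textstyle\sum_k\Box H^{k\bar k}+O(\nu\rho^2).
\]
With $A=1+\Lambda+O(\delta^2E)$, these give \eqref{boxPsi} and \eqref{boxG}.
\end{proof}

\begin{lemma}\label{bochner}
Suppose that a vector field $Y$ satisfies, in normal coordinates,
\begin{equation}\label{vector}
\Box Y^i=\Psi''(\del Y\cdot\sigma-\del_Y\sigma,\ \del_i\sigma)+\Xi^i .
\end{equation}
Then, up to an error $O(\nu(1+\rho^2+|dU|+|dY|^2))$,
\[
\Box|Y|^2\le-\tfrac12|\del Y|^2-|\delbar Y|_A^2+2\Re\IP{\Xi-\del_YU,Y}.
\]
Here the subscript $A$ means that the derivative indices are contracted with $A$.
\end{lemma}
\begin{proof}
By \eqref{boxH}, up to the stated error,
\begin{align*}
\Box|Y|^2={}&2\Re\Psi''(\del Y\cdot\sigma,\del_Y\sigma)-\Psi''(\del_Y\sigma,\del_Y\sigma)\\
&-|\del Y|^2_A-|\delbar Y|_A^2+2\Re\IP{\Xi-\del_YU,Y}.
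\end{align*}
Since $\Psi''\ge0$, the first line is at most $\Psi''(\del Y\cdot\sigma,\del Y\cdot\sigma)$. By Lemma~\ref{algebra}~\emph{iv)}, this is at most $|\del Y|_A^2-\frac12|\del Y|^2$.
\end{proof}

We call $\Xi$ the \emph{source} of $Y$.

\section{Two flows on a Fano manifold}\label{flows}

From now on $M$ is a connected Fano manifold. We fix a weight $\varphi_0$ of degree $1$ for which $\theta_0=dd^c\varphi_0$ is K\"ahler. Both flows involve a weight $\varphi$ of degree $a(t)$ with $\dot a=-1$, and we write
\[
\theta=\theta_\varphi,\qquad W=W_\varphi,\qquad v=\varphi+aG .
\]
Note that $v$ is a global function.

\subsection{The K\"ahler flow}
The first flow, for $0\le t\le1$, is
\begin{equation}\label{kflow}
F=\theta,\qquad\dot\varphi=G,\qquad\varphi(0)=3\varphi_0,\qquad a=3-t .
\end{equation}
It is a strictly parabolic scalar equation, so it has a solution for short time, and it satisfies \eqref{general} in the K\"ahler case. We have $\dot W=Z$, while \eqref{modular} and \eqref{key} give $\Delta W=Z$ in normal coordinates. In view of the second identity in \eqref{modular}, $W$ has zero source. Section~\ref{operator} therefore gives
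\begin{equation}\label{kids}
\Box\Psi=-\rho^2,\qquad\Box|W|^2\le-\tr(L\sigma\sigma^*),\qquad\Box v=-\tr L .
\end{equation}

\subsection{The generalized K\"ahler flow}
In the second flow $0<t_0\le t\le1$, and we take $a=2-t$ and $\kappa=t$. Thus $\FF=tF$ solves \eqref{gk}. We apply the flow construction with $\chi=\varphi+tG$, and let $\varphi$ follow $F$ by a heat equation:
\begin{equation}\label{gflow}
(\del_t+\Lie_{W+tZ})(tF)=\theta+t\theta_G,\qquad
\dot\varphi=G+A\cdot(\theta-F)-\tfrac t2|W|^2 .
\end{equation}

We also carry along a real $1$-form $\gamma$ with
\begin{equation}\label{gamma}
F-\theta=t\,d\gamma .
\end{equation}
Put $\eta=i\gamma^{0,1}$ and $w=A^{i\bar j}\del_i\eta_{\bar j}$, so that $A\cdot d\gamma=-2\Re w$. By \eqref{gflow}, the relation \eqref{gamma} is preserved if
\begin{equation}\label{gammaflow}
\del_t(t\gamma)=-\gamma-i_{W+tZ}F+d^c(G-\dot\varphi)+t\,d\Im w,
\end{equation}
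and we make this equation part of the flow. Its last term is only a choice of gauge. Writing $Y^\flat=-i(i_YF)^{0,1}$, it is equivalent to
\begin{equation}\label{etaflow}
\dot\eta=\delbar\big(w-\tfrac14|W|^2\big)+t^{-1}(W^\flat-2\eta)+Z^\flat .
\end{equation}

\begin{lemma}\label{short}
Suppose that at a time $t_1>0$ we are given $(F,\varphi,\gamma)$ satisfying \eqref{gamma}, with $F$ taming, $\tau=t_1\sigma$, and $\varphi$ of degree $2-t_1$. Then the flow has a smooth solution for a short time, and $\tau=t\sigma$ along it.
\end{lemma}
\begin{proof}
We follow Hamilton \cite[\S\S5--6]{Ham}. Given weights $\chi,\varphi$ on $M\times[t_1,t_2]$ of degrees $2-2t$ and $2-t$, let $\FF=tF$ solve the linear equation \eqref{transport} with the given initial value. Then $\tau=t\sigma$ by Lemma~\ref{flowcon}. On the open set of pairs for which $F$ is taming, consider the smooth tame map
\[
\mathcal P(\chi,\varphi)=\big(\chi-\varphi-tG,\ \ \dot\varphi-G-A\cdot(\theta-F)+\tfrac t2|W|^2,\ \ \varphi(t_1)\big).
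\]
Write a variation of $\chi$ as $(\del_t+W_\chi)k$ with $k(t_1)=0$. By Lemma~\ref{flowcon} and \eqref{moser}, the variation of $H^{i\bar j}$ is $-t^{-1}S^{i\bar j}k$ modulo first order terms, so that of $tG$ is $\Delta k$ modulo first order terms. The linearization of $\mathcal P$ is thus a second order system for $(k,\varphi')$ whose principal part is triangular with diagonal entries $\Box$. Such a system is parabolic, and is uniquely solvable with tame estimates. By the Nash--Moser theorem, $\mathcal P$ is locally invertible.

The equations determine the Taylor series of $(\chi,\varphi)$ at $t_1$ recursively. Choose a pair with this series, and take $t_2$ close to $t_1$. The first two components of its image vanish to infinite order at $t_1$, so they are limits of their time translates, which vanish near $t_1$. The preimage of a nearby translate solves \eqref{gflow} for a short time.

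Finally, solve \eqref{gammaflow} without its last term, which is an ordinary differential equation, to obtain $\gamma_1$. Then $\gamma=\gamma_1+dk_1$ solves \eqref{gammaflow} provided $\Box k_1+2k_1/t=\Im w(\gamma_1)$. We solve this linear equation with $k_1(t_1)=0$.
\end{proof}

The flow has the form \eqref{general}, with $i_UF=\gamma+i_WF$. Define
\[
V^i=H^{i\bar j}\eta_{\bar j},\qquad r=V-\tfrac12W,\qquad \NN=1+\rho^2+|dW|^2+|dr|^2 .
\]
By \eqref{sharp},
\begin{equation}\label{U}
U^i=\tfrac12W^i-r^i+\tau^{ij}\ol{\eta_{\bar j}},\qquad\text{so that}\qquad dU=\tfrac12dW-dr+O(\delta\NN^{1/2}).
\end{equation}
Also $\theta=O(\NN^{1/2})$ by \eqref{gamma}, and hence $\delbar W=O(\delta\NN^{1/2})$.

\begin{proposition}\label{sources}
In any chart, $\Box W$ and $\Box\eta$ are polynomials of degree at most two in $(dH,dW,d\eta)$, with coefficients smooth in $(x,t,H,W,\eta)$. Each quadratic term contains a factor $dH$. Up to errors $O(\nu\NN)$, the source of $W$ is zero and the source of $r$ is
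\[
\tfrac14\del_WW-\tfrac2t\,r+\Xi_1,\qquad|\Xi_1|\le C_0\big(|r|\,|dW|+|dr|\big),
\]
where $C_0$ depends only on $n$ and a bound for $|V|+|W|$. Moreover,
\begin{equation}\label{boxv}
\Box v=-A\cdot F-\tfrac t2|W|^2+(2-t)\Box G .
\end{equation}
\end{proposition}
\begin{proof}
Equation \eqref{boxv} is immediate from \eqref{gflow}. Next, $\dot W=W_{\dot\varphi}$ and $\Delta W^i=A^{m\bar k}\del_m(\sigma^{ji}\varphi_{j\bar k})$. The third derivatives of $\varphi$ cancel in the difference, leaving
\[
\Box W^i=Z^i+\sigma^{ji}\big(\del_jA\cdot(\theta-F)-A\cdot\del_jF-\tfrac t2\del_j|W|^2\big)-A^{m\bar k}\del_m\sigma^{ji}\,\varphi_{j\bar k}.
\]
Here $\theta=F-t\,d\gamma$, and $F$ is a smooth function of $(H,\tau)$. So the right side has the stated form, and it is $O(\nu\NN)$ by \eqref{sizes}. By \eqref{modular}, it is the source of $W$.

By \eqref{gamma}, $\delbar\eta=iF^{0,2}/t$ is a smooth function of $(t,H,\sigma)$. From \eqref{etaflow},
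\[
\Box\eta_{\bar k}=\del_{\bar k}A^{i\bar j}\,\del_i\eta_{\bar j}+A^{i\bar j}\del_i(\delbar\eta)_{\bar k\bar j}
-\tfrac14\del_{\bar k}|W|^2+t^{-1}(W^\flat-2\eta)_{\bar k}+Z^\flat_{\bar k},
\]
which again has the stated form. We evaluate it in normal coordinates, modulo $O(\nu\NN)$. The second and fifth terms are negligible, and the third is $-\frac14W^j\ol{\del_kW^j}$. The fourth is $-2r^k/t$, since $W^\flat_{\bar k}=W^k+O(t\delta)$. Differentiating Lemma~\ref{algebra}~\emph{i)} with respect to $\ol\sigma$ shows that the first is $\Psi''(\del V\cdot\sigma,\del_k\sigma)$. Combining this with \eqref{boxH}, we see that $V$ has source
\[
V^j\big(\del_jU^i+\ol{\del_iU^j}\big)-\tfrac14W^j\ol{\del_iW^j}-\tfrac2t\,r^i .
\]
Now substitute $V=\frac12W+r$ and \eqref{U}. The two terms $W^j\ol{\del_iW^j}$ cancel, and we obtain the result. This cancellation is the reason for the term $-\frac t2|W|^2$ in \eqref{gflow}.
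\end{proof}

\subsection{Continuation}
We now show that bounds which involve no background metric are enough to prevent singularities. In this subsection, constants $C$ may depend on the particular solution. The first ingredient replaces the sub-mean value inequality for plurisubharmonic functions.

\begin{lemma}\label{area}
Let $F=a\theta_0+dd^cf+d\gamma$ tame $I$, with $1\le a\le3$. Suppose that $|\gamma(\xi)|^2\le K^2F(\xi,I\xi)$ and that $F^{1,1}\le N\theta_0$, where $N\ge2$. If $\bar f$ is the mean of $f$ with respect to $\theta_0^n$, then
\[
\|f-\bar f\|_{L^1}\le C,\qquad \sup f\le\bar f+C\sqrt{\log N},
\]
where $C$ depends only on $(M,\theta_0)$ and $K$.
\end{lemma}
\begin{proof}
Assume $\bar f=0$. The integral of $F\wedge\theta_0^{n-1}$ is cohomological, so $F^{1,1}$ is bounded in $L^1$ and $\gamma$ is bounded in $L^2$. The $\theta_0$-Laplacian of $f$ is therefore bounded in $L^1+W^{-1,2}$, and $f$ is bounded in $W^{1,1}$.

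Choose a coordinate ball of radius $2$ about a given point, from a uniform family of charts. For $\frac12\le|\xi|\le1$, consider the disc $z\mapsto z\xi$, $|z|\le1$. Let $\alpha(s)$ be the $F$-area of $\{|z|\le s\}$, let $\ell(s)$ be the length of its boundary, and let $m(s)$ be the mean of $f$ on that boundary. By Stokes' theorem and $\alpha\ge0$,
\[
\pi s\,m'(s)\ge-Cs^2-K\ell(s).
\]
We have $\ell(s)\le C\sqrt N s$, and $\ell(s)^2\le2\pi s\,\alpha'(s)$ by Cauchy--Schwarz. Using the first bound for $s\le N^{-1/2}$ and the second for larger $s$, we get
\[
f(0)\le m(1)+C+C\int_0^1\ell(s)\frac{ds}s\le m(1)+C+C\sqrt{\alpha(1)\log N}.
\]
Now average over $\xi$. The average of $m(1)$ is bounded by $C\|f\|_{L^1}$. The average of $\alpha(1)$ is also bounded, because $\alpha(1)$ is the boundary integral of $a\,d^c\varphi_0+d^cf+\gamma$, and this form is bounded in $L^1$.
\end{proof}

For a function $m$ on space-time, let $\|m\|$ be the supremum of the solution of $\Box u=|m|$ with zero initial value, defined by integration against the fundamental solution. This is a Kato norm. It satisfies the Cauchy--Schwarz inequality, and the indicator function of a time interval has norm at most its length. By the maximum principle, if $\Box k\le-m+m'$ with $m\ge0$, then
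\begin{equation}\label{kato}
\sup k\le\sup_{\text{initial time}}k+\|m'\|,\qquad\|m\|\le\operatorname{osc}k+\|m'\| .
\end{equation}

\begin{proposition}\label{continue}
The K\"ahler flow exists on $[0,1]$. A solution of the generalized K\"ahler flow on $[t_0,T)$, $T\le1$, extends smoothly to $t=T$ if it satisfies \eqref{standing} and
\[
|V|+|W|\le K',\qquad\|\NN\|<\infty,\qquad\delta E^5\le c(n,p,K').
\]
\end{proposition}
\begin{proof}
We treat both flows together. For the K\"ahler flow put $\gamma=0$, $\nu=0$ and $\NN=1+\rho^2$. Then \eqref{kids} shows that $\Psi$, $W$, $v$ and $\|\NN\|$ are bounded. For the other flow, $v$ is bounded by \eqref{boxv} and \eqref{boxG}.

\emph{Step 1: $h$ is uniformly equivalent to $\theta_0$.} Put $\Phi=\log\det h+\varphi_0$. Proposition~\ref{metric} gives $|\Box\Phi+A\cdot\theta_0|\le C\NN$. We also use the Chern--Lu inequality \cite{Lu}, that is, the curvature lower bound for $dd^c\log|s|^2$, where $s$ is the identity viewed as a holomorphic section of $(T^*,H)\otimes(T,\theta_0)$. It gives
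\[
\Box\log\tr_h\theta_0\le|\Box H|+C|dH|^2+CA\cdot\theta_0\le C\NN+CA\cdot\theta_0 .
\]
By \eqref{kato}, both $\Phi$ and $\log\tr_h\theta_0+C\Phi$ are bounded above. Hence
\begin{equation}\label{twosided}
C^{-1}e^{C\Phi}\theta_0\le F^{1,1}\le Ce^{-C\Phi}\theta_0 .
\end{equation}
The function $f=\varphi-a\varphi_0=v-a\Psi-a\Phi$ differs from $-a\Phi$ by a bounded amount, and $F=a\theta_0+dd^cf+d(t\gamma)$. The integral of $F^n$ is bounded below, while $F^n\le Ce^\Phi\theta_0^n$ and $\Phi\le C$. It follows that $f\le C$ on a set whose $\theta_0$-volume is bounded below. Lemma~\ref{area} now gives $\bar f\le C$ and, with \eqref{twosided},
\[
\sup_M(-\Phi)\le C+C\big(C+\sup_M(-\Phi)\big)^{1/2}
\]
at each time. So $\Phi$ is bounded, and the claim follows from \eqref{twosided}.

\emph{Step 2: subsolutions.} Let $\uu$ denote the components of $(H,W,\eta)$ in a fixed finite atlas, or of $H$ alone for the K\"ahler flow. We write $\lesssim$ for inequalities which hold up to a term $C(1+|d\uu|)$. For a constant vector field $\xi\ne0$ in one of the charts, we claim that
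\[
\Box\Psi\lesssim-\tfrac12\rho^2,\qquad|\Box G|\lesssim C_1\nu\rho^2,\qquad
\Box|\xi|^2\lesssim-\tfrac14|\del\xi|^2+C_1\nu\rho^2|\xi|^2,
\]
where $C_1=C_1(n,p,K')$ and $\del\xi$ is computed in normal coordinates. The first two follow from Proposition~\ref{metric}. For the third, the leading terms of $\Box|\xi|^2$ are $\Psi''(\del_\xi\sigma,\del_\xi\sigma)-|\del\xi|_A^2$. We have $\del_\xi\sigma=\del\xi\cdot\sigma+\Lie_\xi\sigma$ with $\Lie_\xi\sigma$ bounded, so Lemma~\ref{algebra}~\emph{iv)} applies. The cross term $O(\delta E\rho|\del\xi||\xi|)$ is absorbed by Cauchy--Schwarz.

Put $b=4C_1\nu$. Then each of the functions
\begin{equation}\label{subs}
\Psi,\qquad b\Psi-G,\qquad e^{b\Psi}|\xi|^2
\end{equation}
satisfies $\Box(\cdot)\lesssim0$. Only the last needs comment. After division by $e^{b\Psi}$, its cross term is $O(bE^{3/2}\rho|\xi|(|\del\xi|+\delta\rho|\xi|))$ by \eqref{sizes}. This is at most $\frac14|\del\xi|^2+\frac b4\rho^2|\xi|^2$, because $bE^3=4C_1\delta E^5$ is small. We may also assume that $(n+1)b<1$.

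\emph{Step 3: $d\uu$ is bounded.} Otherwise, choose points at times $t_k\to T$ where $|d\uu|$ is maximal for $t\le t_k$ and tends to infinity. Rescale parabolically so that this maximum is $1$. By Step~1 and Propositions~\ref{metric} and~\ref{sources}, the rescaled $\uu$, $d\uu$ and $\Box\uu$ are bounded, and $\Box$ is uniformly parabolic. The Krylov--Safonov, $L^q$ and Schauder estimates \cite{Lie} give a bounded smooth limit on $\CC^n\times(-\infty,0]$ with $d\uu(0,0)\neq0$. In the limit $\sigma$ and $\kappa$ are constant, and the functions \eqref{subs} are bounded subsolutions which depend only on $H$.

We now argue as in the proof of the Evans--Krylov theorem. By the weak Harnack inequality, a bounded subsolution converges to its supremum in normalized measure on $B_R\times(-2R^2,-R^2)$ as $R\to\infty$. Apply this to $\Psi$, and to $e^{b\Psi}|\xi|^2$ for finitely many $\xi$ whose lengths determine $h$. We find that $h$ converges in this sense to a constant metric $h_\infty$. Therefore the supremum of each function in \eqref{subs} is its value at $h_\infty$. With $y=\Psi(h_\infty)-\Psi(h)\ge0$, this says that
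\[
h\le e^{by}h_\infty,\qquad G(h_\infty)-G(h)\le by .
\]
The first inequality gives $G(h_\infty)-G(h)\ge(1-nb)y$. Hence $y=0$, and then $h\le h_\infty$ and $\det h\ge\det h_\infty$. So $h$ is constant. By Proposition~\ref{sources}, the limits of $W$ and $\eta$ are now bounded ancient solutions of a heat equation with constant coefficients, and are constant too. This is a contradiction.

The same interior estimates now bound all derivatives of $\uu$ as $t\to T$. Since $f$ is bounded and $dd^cf=F-t\,d\gamma-a\theta_0$, they also bound all derivatives of $\varphi$.
\end{proof}

\section{K\"ahler metrics in which the Poisson tensor is small}\label{small}

\begin{theorem}\label{smallthm}
Let $\sigma$ be a holomorphic Poisson structure on a Fano manifold. There is a constant $K$ such that, for every sufficiently small $\delta>0$, some weight $\varphi$ of degree $2$ defines a K\"ahler form $\omega=dd^c\varphi$ for which
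\[
|\sigma|<\delta,\qquad|W_\varphi|\le K,\qquad|\varphi+2\log\det h|<\delta^{-3}.
\]
\end{theorem}
\begin{proof}
Run the K\"ahler flow with $p=\frac14$ and $\eps$ small. It exists up to $t=1$ by Proposition~\ref{continue}. In this proof, constants are independent of $\eps$. By \eqref{kids}, $|W|$ is bounded by its initial maximum $K$, and $\Psi\le C\eps^{-1/2}$. Since $\tr L\le C\Psi$, we also get $|v|\le C\eps^{-1/2}$.

Let $x$ be the largest eigenvalue of $\eps^{-2}\sigma\sigma^*$. Then $\Psi\le n(1+x)^{1/4}$, and the corresponding eigenvalue of $L$ is at least $\frac12(1+x)^{1/4}$. Hence
\[
\Box\big(t\Psi+2n\eps^{-2/5}|W|^2\big)\le n(1+x)^{1/4}(1-\eps^{8/5}x)\le2n\eps^{-2/5}.
\]
At $t=1$ this gives $x^{1/4}\le\Psi\le C\eps^{-2/5}$, that is, $|\sigma|\le C\eps^{1/5}$. Take $\eps$ to be a small fixed multiple of $\delta^5$. Then $|\sigma|<\delta$, and $|\varphi+2\log\det h|=|v-2\Psi|\le C\delta^{-5/2}$.
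\end{proof}

\section{Large generalized K\"ahler deformations}\label{large}

Theorem~\ref{smallthm} makes $\sigma$ small, but the modular vector field is merely bounded. As a result, the term $\frac14\del_WW$ in Proposition~\ref{sources} is not a small perturbation. We control it with the identity
\begin{equation}\label{fano}
W^i=\sigma^{ji}\del_jv-aZ^i,
\end{equation}
which is available because we work on the anticanonical ray. It shows that $W$ is almost tangent to the directions in which $\Box$ diffuses rapidly.

\begin{theorem}\label{main}
Let $(M,I)$ be a Fano manifold, let $\sigma$ be any holomorphic Poisson structure on it, and let $\lambda>0$. Then the class $2\pi\lambda\,c_1(M)$ contains a symplectic form $F$ which tames $I$ and solves \eqref{gk}. Thus $F$ defines a generalized K\"ahler structure of symplectic type with Poisson tensor $Q$.

It may be chosen so that $J=I-QF$ is the image of $I$ under an isotopy preserving $Q$, and so that $\sup|I-J|_g$ is as small as we wish.
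\end{theorem}
\begin{proof}
If $F$ solves \eqref{gk} for $\lambda\sigma$, then $\lambda F$ solves it for $\sigma$. So we may assume $\lambda=1$. Let $K$, $\delta$, $\omega$ be as in Theorem~\ref{smallthm}, and write $\omega=dd^c\varphi_*$. We run the generalized K\"ahler flow with
\[
\eps=\delta^5,\qquad E=8n\,\delta^{-8p},
\]
where $p\le\frac1{100}$ is fixed in Step~2 in terms of $n$ and $K$. Below, $C_0$ denotes constants depending only on $n,K$, while $C$ may also depend on $p$. The symbol $o(1)$ refers to $\delta\to0$, uniformly in $t_0$ and in the time interval.

\emph{Step 1: initial data.} Solve \eqref{transport} with $\chi=(1-t)\varphi_*$ and $\FF(0)=0$. Then $F=\FF/t$ is smooth at $t=0$, where it equals $\omega$. Put $\varphi=(1-\frac t2)\varphi_*$. Since $\chi=\del_t(t\varphi)$, the relation \eqref{gamma} holds with
\[
\gamma=-t^{-2}\int_0^ts\,i_{W_\chi}F\,ds .
\]
As $t\to0$, this form tends to $-\frac12i_W\omega$, so $r\to0$. We may therefore start the flow at a time $t_0>0$ at which
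\[
\Psi\le E/4,\qquad|W|\le K+\delta,\qquad|r|\le\delta,\qquad|v|\le\delta^{-3}+E .
\]

Consider any closed interval $[t_0,T']\subset[t_0,1]$ on which the flow exists and satisfies
\begin{equation}\label{boot}
\Psi\le E,\qquad|W|\le K+1,\qquad|r|\le1 .
\end{equation}
The first bound gives $|\sigma|\le C\eps E^{1/(2p)}\le C\delta$. So \eqref{standing} holds with $C\delta$ in place of $\delta$. Moreover $\delta E^5=o(1)$, and in particular $\nu E=o(1)$. We shall improve each bound in \eqref{boot}.

\emph{Step 2: Kato norms and the bound on $\Psi$.} Put
\[
D^2=|\del W|^2+|\del r|^2+|\delbar W|_A^2+|\delbar r|^2_A\ \ge\ |dW|^2+|dr|^2 .
\]
The singular term in the source of $r$ contributes $-4|r|^2/t\le0$ to $\Box|r|^2$. Thus Lemma~\ref{bochner}, Proposition~\ref{sources} and \eqref{boxPsi} give
\begin{align*}
\Box(|W|^2+|r|^2)&\le-\tfrac14D^2+C_0+C\nu\NN,\\
\Box\Psi&\le-\rho^2+C_0\,pE\,D+C\nu\NN .
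\end{align*}
By \eqref{kato},
\[
\|D^2\|\le C_0+C\nu\|\NN\|,\qquad\|\rho^2\|\le E+C_0\,pE\,\|D^2\|^{1/2}+C\nu\|\NN\| .
\]
Since $\NN\le1+\rho^2+D^2$ and $\nu E=o(1)$, it follows that for small $\delta$
\begin{equation}\label{norms}
\|D^2\|\le C_0,\qquad\|\rho^2\|\le CE,\qquad\nu\|\NN\|=o(1).
\end{equation}
Applying \eqref{kato} again gives $\Psi\le E/4+C_0\,pE+o(1)$. We fix $p$ so that this last $C_0$ satisfies $C_0p\le\frac14$. Then $\Psi\le\frac34E$.

\emph{Step 3: derivatives along $W$ are small.} By \eqref{boxv}, \eqref{boxG} and \eqref{norms} we have $\|\Box v\|\le CE$, and so $|v|\le C\delta^{-3}$. The identity $\Box v^2=2v\Box v-2|\del v|_A^2$ then gives $\||\del v|^2\|\le C\delta^{-6}$.

Let $\Pi$ be the orthogonal projection onto the sum of the eigenspaces of $\sigma\sigma^*$ with eigenvalue less than $\delta^8$. By \eqref{fano} and \eqref{sizes}, $|\Pi W|\le\delta^4|\del v|+C\delta E\rho$. Hence
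\[
\big\||\Pi W|^2\big\|\le C\delta^2E^3=o(1).
\]
On the remaining eigenspaces, $L\ge\mu:=2q(\delta^{-2})$, and $\mu\to\infty$ as $\delta\to0$. So every $(1,0)$-form $\xi$ satisfies $|\xi_iW^i|\le(C\mu^{-1/2}+|\Pi W|)\,|\xi|_A$, and Cauchy--Schwarz gives
\begin{equation}\label{fast}
\|\xi_iW^i\|\le o(1)\,\big\||\xi|_A^2\big\|^{1/2}.
\end{equation}

We apply this to the derivatives of $k=|Y|^2$, where $Y=W$ or $Y=tr+cW$ with $c\in\{\pm1,\pm i\}$. The factor $t$ removes the singular term from the source of $Y$. Hence Lemma~\ref{bochner} gives $\Box k\le m$, where $m=C(1+D+\nu\NN)$ has $\|m\|\le C$. From $\Box k^2\le2km-2|\del k|_A^2$ we obtain $\||\del k|^2_A\|\le C$. By \eqref{fast}, $\|\del_Wk\|=o(1)$.

By polarization, the same holds for the real and imaginary parts of $t\IP{W,r}$. Splitting the time interval at any $t_1\in(0,1)$, and using \eqref{norms} for $t\le t_1$, we find
\[
\|\del_W\IP{W,r}\|+\|\del_W\IP{r,W}\|\le C\sqrt{t_1}+o(1)/t_1 .
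\]
Since $t_1$ is arbitrary, we conclude that
\begin{equation}\label{alongW}
\big\|\del_W|W|^2\big\|+\|\del_W\IP{W,r}\|+\|\del_W\IP{r,W}\|+\big\||\del_W\bar r|\big\|=o(1).
\end{equation}
For the last term we used \eqref{fast} and the bound on $|\delbar r|_A^2$ contained in \eqref{norms}.

\emph{Step 4: the bounds on $W$ and $r$.} Modulo $O(\nu\NN)$, the Leibniz rule, \eqref{U} and the smallness of $\delbar W$ give
\[
\IP{\del_WU,W}=\del_W\IP{\tfrac12W-r,W},\qquad
\IP{\del_WW,r}=\del_W\IP{W,r}-W^i\,\del_W\ol{r^i}.
\]
By \eqref{alongW}, both expressions have Kato norm $o(1)$. Lemma~\ref{bochner} and \eqref{kato} now give $|W|^2\le K^2+o(1)$. For $r$, after absorbing the terms $|r||dr|$, they give
\[
\Box|r|^2\le C(1+D)|r|^2+m',\qquad\|m'\|=o(1).
\]
By \eqref{norms}, the restriction of $C(1+D)$ to a time interval of length $s\le1$ has Kato norm at most $C\sqrt s$. So we may divide $[t_0,T']$ into a bounded number of intervals on each of which this norm is at most $\frac12$. On each of them, the supremum of $|r|^2$ is at most twice its value at the left endpoint, plus $o(1)$. Therefore $|r|=o(1)$.

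\emph{Step 5: conclusion.} For small $\delta$, all three bounds in \eqref{boot} have been strictly improved. By \eqref{norms}, Proposition~\ref{continue} applies on any half-open interval on which they hold. Together with Lemma~\ref{short}, this shows that the flow exists and satisfies \eqref{boot} on all of $[t_0,1]$.

At $t=1$, the form $F$ tames $I$ and has $\tau=\sigma$, so it solves \eqref{gk}. Its class is $[\theta]=2\pi c_1(M)$. We have $|I-J|_g=|QF|_g\le C\delta$. Finally, $tF$ solves \eqref{transport} on $[0,1]$, starting from zero, for a piecewise smooth family of weights $\chi$. By Lemma~\ref{flowcon}, $J$ is the image of $I$ under the flow of $W_\chi$, and this flow preserves $Q$.
\end{proof}

Following \cite{APS}, call a class in $H^2(M,\mathbb R)$ \emph{$\sigma$-compatible} if it contains a taming solution of \eqref{gk}. The set of such classes is the analogue of the K\"ahler cone.

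\begin{corollary}\label{cone}
Let $M$ be a Fano manifold with $b_2(M)=1$. For every holomorphic Poisson structure $\sigma$ on $M$, the $\sigma$-compatible classes are exactly the K\"ahler classes.
\end{corollary}
\begin{proof}
A taming form has $\int F\wedge\theta_0^{n-1}>0$, so its class is a positive multiple of $c_1(M)$. The converse is Theorem~\ref{main}.
\end{proof}

\begin{example}
A homogeneous quadratic Poisson bracket on $\CC^{n+1}$ descends to $\CC P^n$. By Corollary~\ref{cone}, every such structure underlies a generalized K\"ahler metric in the Fubini--Study class. This includes all multiples of the elliptic brackets of Sklyanin and Feigin--Odesskii.
\end{example}

The theorem also has consequences for manifolds which are not Fano.

\begin{corollary}
Let $\iota:(M',\sigma')\to(M,\sigma)$ be a holomorphic Poisson immersion into a Fano manifold. Then every positive multiple of $\iota^*c_1(M)$ is $\sigma'$-compatible.
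\end{corollary}
\begin{proof}
Taming solutions of \eqref{gk} pull back to taming solutions under holomorphic Poisson immersions \cite[\S2.3]{APS}.
\end{proof}

\begin{remarks}\mbox{}
\begin{enumerate}
\item The Hamiltonian in Theorem~\ref{main} is chosen by the flow and depends on $\lambda$. We do not claim that the family obtained in \cite{G1,G2} from a given K\"ahler form remains positive for all time.
\item Corollary~\ref{cone} does not extend to all compact K\"ahler manifolds. For a holomorphic $2$-form $\Omega$ and a solution $F$, the form $\Omega\wedge F^{n-1}$ is a nonzero universal multiple of $\IP{\sigma,\Omega}F^n$. So if the constant $\IP{\sigma,\Omega}$ is nonzero, as on a K3 surface, no class of type $(1,1)$ is $\sigma$-compatible. We do not know whether this is the only obstruction. For a general K\"ahler class the complex structure $J$ moves in moduli, and we have no replacement for \eqref{fano}.
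\end{enumerate}
\end{remarks}

\end{document}
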